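\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\mP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\fE}{\mathfrak E}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hP}{\widehat{\mathbf P}}
\newcommand{\hE}{\widehat{\mathbf E}}
\DeclareMathOperator{\tr}{tr}

\title{Genericity of simple Lyapunov spectrum and of Floquet bundles\\ for random parabolic equations in any dimension}
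\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Lyapunov spectrum of $u_t=\Delta u+V(\theta_t\omega,x)u$ on a compact manifold of any dimension, over any aperiodic ergodic flow, when only the bounded potential $V$ may be perturbed. First, we show that for every $k$ an open and dense set of potentials has an exponential separation of index $k$. The same holds for deterministic time-dependent potentials. Second, the first $k$ exponents are finite, simple and analytic on an open and dense set. For a generic potential all exponents are finite, simple and rationally independent. Finally, in dimension at most three, the Floquet bundles of a generic potential span the phase space and no nonzero solution decays superexponentially. No condition on the gaps between the eigenvalues of $\Delta$ is needed.
\end{abstract}

\tableofcontents

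\section{Introduction}

The multiplicative ergodic theorem of Oseledets \cite{Os} was extended to compact operators on Hilbert spaces by Ruelle \cite{Ru82}; see \cite{LL} for Banach spaces. Parabolic equations with random coefficients are a main reason for these extensions. The basic example is
\begin{equation}\label{eq}
u_t=\Delta u+V(\theta_t\omega,x)\,u ,
\end{equation}
which is the linearization of a scalar reaction--diffusion equation along a stationary random solution. The ergodic theorem does not say how many exponents of \eqref{eq} are finite, whether they are simple and stable, or whether the Oseledets spaces span the phase space. Such information is the starting point for invariant manifolds and normal forms. In this paper we obtain it for generic $V$.

\medskip
\noindent\emph{Earlier work on generic linear cocycles.}
Millionshchikov \cite{Mi} proved that integral separation is dense among bounded linear ordinary differential equations. For bounded matrix cocycles, Arnold and Cong \cite{AC} proved that simple spectrum is dense in $L^\infty$, and Cong \cite{Co} that integral separation is open and dense. Bessa and Carvalho \cite{BC} extended the dichotomy of Bochi and Viana \cite{BV} to compact operators. Our starting point is the paper of Doan \cite{Do}. It shows that the first $k$ exponents of a bounded random compact operator on a Hilbert space are simple and analytic on an open and dense set.

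In \cite{BC,Do} the solution operator may be changed by an arbitrary small compact operator. One truncates it to finite rank, or moves one vector while fixing all orthogonal ones. The perturbed cocycle does not come from an equation of the form \eqref{eq}, so these results give no information on \eqref{eq}. A change of the potential acts on all modes at once, and it can neither truncate the dynamics nor move a single vector.

\medskip
\noindent\emph{Earlier work on parabolic equations and the contribution of this paper.}
On an interval, Chow, Lu and Mallet-Paret \cite{CLM} constructed a complete family of exponentially separated one-dimensional Floquet bundles. Their proof counts zeros of solutions, which has no analogue in higher dimensions. There the maximum principle yields the first bundle only \cite{PT,HPS,MS}. For potentials independent of time, generic simplicity of all eigenvalues is a theorem of Uhlenbeck \cite{Uh}. For time-dependent potentials in dimension $d\ge2$ we know of no result on the other exponents, even on their finiteness, unless large spectral gaps or spatial averaging \cite{MPS} are available. The difficulty is real: without spectral gaps there are abstract time-periodic parabolic equations all of whose solutions decay superexponentially \cite{EKZ}; see also \cite[Section 9]{Ku}.

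We prove that a generic equation \eqref{eq}, in any dimension, has an exponential separation of every index (Theorem A). Its exponents are then all finite and simple, and generically they are also nonresonant (Theorem B). For $d\le3$ its Floquet bundles are complete (Theorem C). Thus the one-dimensional picture of \cite{CLM} holds generically in dimensions two and three.

The proof has three ingredients.
\begin{itemize}
\item The solution operator is analytic along the segment from $V$ to any other potential. This transfers control estimates for the free heat equation, which come from the spectral inequality \cite{JL}, to small perturbations of an unknown $V$.
\item To open a gap between singular values we add noise to $V$ and weight each sample by the squared norm of its solution operator. We then adapt the martingale used for the purification of quantum trajectories by Maassen and K\"ummerer \cite{MK} and by Benoist, Fraas, Pautrat and Pellegrini \cite{BFPP}. Their setting is finite-dimensional and stationary. Ours is neither, and the first ingredient supplies the missing compactness.
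\item Completeness follows from Herman's subharmonicity argument \cite{He}, combined with an estimate for the cost of a hole in a Fermi sea, in the spirit of \cite{FLLS}.
\end{itemize}

Section \ref{s2} states the results and Section \ref{s3} contains the preparatory results. Theorems A, B and C are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The Appendix collects the classical tools that we use.

\section{Preliminaries and the statement of the main results}\label{s2}

Let $M$ be a compact connected smooth Riemannian manifold of dimension $d\ge1$, with or without smooth boundary. Let $\Delta$ be its Laplacian on $H=L^2(M)$, with the Dirichlet or the Neumann condition if $\partial M\ne\emptyset$. The eigenvalues of $-\Delta$ are $0\le\mu_1\le\mu_2\le\cdots$, with real orthonormal eigenfunctions $\varphi_j$. Recall that $\#\{j:\mu_j\le\mu\}\le C(1+\mu)^{d/2}$.

Let $\fE$ be $L^\infty(M)$ or $C^r(M)$ for an integer $r\ge0$. For an interval $I$, let $\cV(I)$ be the Banach space of real measurable functions on $I\times M$ with
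\[
\|V\|:=\operatorname*{ess\,sup}_{t}\|V(t,\cdot)\|_{\fE}<\infty .
\]
We write $\|V\|_\infty\le\|V\|$ for the supremum norm, and $U_V(t,s)$ for the evolution operator of $u_t=\Delta u+Vu$. Potentials are real unless we say otherwise.

\begin{definition}
A potential $V\in\cV(\R)$ is \emph{$k$-separated} with constants $C,\gamma>0$ if there are projections $P(t)$ of rank $k$ on $H$ such that $\|P(t)\|\le C$, $U_V(t,s)P(s)=P(t)U_V(t,s)$, and
\[
\|U_V(t,s)u\|\ge C^{-1}e^{-C(t-s)},\qquad
\|U_V(t,s)v\|\le Ce^{-\gamma(t-s)}\|U_V(t,s)u\|
\]
for all $t\ge s$ and all unit vectors $u\in\operatorname{ran}P(s)$, $v\in\ker P(s)$.
\end{definition}

Let $(\theta_t)_{t\in\R}$ be a measurable ergodic flow preserving a Lebesgue probability space $(\Omega,\mP)$. It is \emph{aperiodic} if almost no point is periodic. An invertible ergodic map of a non-atomic space, as in \cite{Do}, is covered through its suspension. Define $\cV(\Omega)$ as above, with $\omega$ in place of $t$. For $V\in\cV(\Omega)$ put $V_\omega(t,x)=V(\theta_t\omega,x)$ and $U_V(t,\omega)=U_{V_\omega}(t,0)$. This is a cocycle of compact injective operators.

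\begin{theorem}[Multiplicative ergodic theorem \cite{Ru82,LL}]\label{MET}
For almost every $\omega$ the limits
\[
L_k(V)=\lambda_1(V)+\dots+\lambda_k(V)=\lim_{t\to\infty}\frac1t\log\|\Lambda^kU_V(t,\omega)\|
\]
exist and do not depend on $\omega$. The exponents $\lambda_j\in[-\infty,\infty)$, counted with multiplicity, decrease to $-\infty$. Each finite exponent has a measurable equivariant Oseledets space whose dimension is its multiplicity. The elements of this space extend to solutions on $\R$ with $\|u(t)\|\le Ce^{C|t|}$. If $\lambda_k>-\infty$, the sum of these spaces contains a $k$-plane whose volume grows at the rate $L_k$.
\end{theorem}

Our first result says that every potential is close to a ball of $k$-separated ones, with uniform constants.

\medskip
\noindent\textbf{Theorem A (Genericity of exponential separation).}
\emph{Let $k\in\N$, $\beta\ge1$ and $\eps\in(0,1)$. There are $\delta,C,\gamma>0$, depending only on $k,\beta,\eps,M,\fE$, with the following properties.
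\begin{itemize}
\item[(i)] For each $V\in\cV(\R)$ with $\|V\|\le\beta$ there is $\widetilde V$ with $\|\widetilde V-V\|\le\eps$ such that every $V'$ with $\|V'-\widetilde V\|<\delta$ is $k$-separated with constants $C,\gamma$.
\item[(ii)] Let $\theta$ be aperiodic. For each $V\in\cV(\Omega)$ with $\|V\|\le\beta$ there is $\widetilde V$ with $\|\widetilde V-V\|\le\eps$ such that, for every $V'$ with $\|V'-\widetilde V\|<\delta$, almost every $V'_\omega$ is $k$-separated with constants $C,\gamma$. Moreover, $L_k$ is real analytic on this ball, and $L_k(\widetilde V)\ge L_k(V)-1$.
\end{itemize}}

\noindent\textbf{Theorem B (Genericity of simplicity, analyticity and nonresonance).}
\emph{Let $\theta$ be aperiodic.
\begin{itemize}
\item[(i)] For each $k\in\N$ there is an open and dense set $\cG_k\subset\cV(\Omega)$ on which $\lambda_1,\dots,\lambda_k$ are finite and real analytic and $\lambda_1>\dots>\lambda_k>\lambda_{k+1}$. For $V\in\cG_k$, almost every $V_\omega$ is $j$-separated for all $j\le k$, with constants independent of $\omega$.
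\item[(ii)] For all $V$ in a residual subset of $\cV(\Omega)$, the exponents $\lambda_1>\lambda_2>\cdots$ are finite and linearly independent over $\mathbb Q$.
\end{itemize}}

Let $E_\infty(\omega)$ be the closed span of the Oseledets spaces. We call $V$ \emph{complete} if, for almost every $\omega$, we have $E_\infty(\omega)=H$ and no nonzero solution of \eqref{eq} decays faster than every exponential as $t\to+\infty$.

\medskip
\noindent\textbf{Theorem C (Genericity of completeness).}
\emph{Let $d\le3$.
\begin{itemize}
\item[(i)] For every $V\in\cV(\Omega)$, the potential $zV$ is complete for Lebesgue almost every $z\in\R$.
\item[(ii)] If $\theta$ is aperiodic, the complete potentials form a residual subset of $\cV(\Omega)$.
\end{itemize}}

\begin{remark}
Theorems B and C together describe a generic equation \eqref{eq} with $d\le3$. It has one Floquet solution $u_j$, up to a scalar factor, for each exponent $\lambda_j$. The vectors $u_j(0)$ span a dense subspace of $H$. Every nonzero solution satisfies $\|u(t)-cu_j(t)\|=O(e^{-\gamma t}\|u_j(t)\|)$ for some $j$, $c\neq0$ and $\gamma>0$. We do not know whether Theorem C holds for $d\ge4$.
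\end{remark}

\section{Preparatory results}\label{s3}

In this section $k\in\N$, $\beta\ge1$ and $\eps\in(0,1)$ are fixed. Constants $C,c>0$ may depend on these and on $M,\fE$, but not on $V$.

\subsection{Exterior powers and frequency}

Identify $\cH=\Lambda^kH$ with the antisymmetric functions in $L^2(M^k)$, so that
$\langle u_1\wedge\dots\wedge u_k,v_1\wedge\dots\wedge v_k\rangle=\det\langle u_i,v_j\rangle$.
Vectors of the form $u_1\wedge\dots\wedge u_k$ are called \emph{decomposable}; they form a closed set. We write $(\Psi\otimes\Phi)\Xi=\langle\Xi,\Phi\rangle\Psi$, and we extend $\langle\cdot,\cdot\rangle$ bilinearly to complex vectors. The operator $T_V=\Lambda^kU_V$ is the evolution operator of
\[
\Psi'=-A\Psi+\widehat V\Psi,\qquad A=-\sum_{i=1}^k\Delta_{x_i},\qquad \widehat V=\sum_{i=1}^kV(t,x_i).
\]
It is an entire function of the complex potential $V\in L^\infty$, and $\|T_V(t,s)\|\le e^{k\|V\|_\infty(t-s)}$. For real $V$, its adjoint is the evolution operator of the time-reversed potential.

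The \emph{frequency} of a nonzero vector $\Psi$, and of a nonzero positive trace class operator $S$, is
\[
\cN(\Psi)=\frac{\|A^{1/2}\Psi\|^2}{\|\Psi\|^2},\qquad \cN(S)=\frac{\tr(AS)}{\tr S}.
\]
Since $A$ has compact resolvent, the convex set $\cS_R=\{S\ge0:\tr S=1,\ \cN(S)\le R\}$ is compact in the trace norm. Let $\Phi_\star=\varphi_1\wedge\dots\wedge\varphi_k$, an eigenvector of $A$ with eigenvalue $\alpha=\mu_1+\dots+\mu_k$.

\begin{lemma}\label{basic}
Let $t>0$.
\begin{itemize}
\item[(i)] On bounded subsets of $L^\infty$, the Hilbert--Schmidt norms of $T_V(t,0)$ and $A^{1/2}T_V(t,0)$ are bounded, and $V\mapsto T_V(t,0)$ is continuous from the weak$^*$ topology to the operator norm.
\item[(ii)] If $\|V\|_\infty\le\beta+1$, then $T_V(t,0)$ is injective and $\|T_V(t,0)\|\ge e^{-C(1+t^2)}$.
\item[(iii)] Let $\nu$ be a probability law on the operators $T=T_V(1,0)$ with $\|V\|_\infty\le\beta+1$. If $S'=\int TST^*\,d\nu$, then
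\begin{equation}\label{freq}
\cN(S')\le\frac12\log\frac{\tr S}{\tr S'}+C .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The kernel of $U_V(t,0)$ is dominated by $e^{t\|V\|_\infty}$ times the heat kernel, which bounds $\|T_V\|_{\HS}$. Duhamel's formula bounds $\|A^{1/2}T_V(t,t/2)\|$, and this gives the second bound. Let $V_n\to V$ weak$^*$, and let $u_n,w_n$ be unit vectors. Then
\[
\langle(U_{V_n}-U_V)(t,0)u_n,w_n\rangle=\int_0^t\!\!\int_M(V_n-V)\,\bigl(U_V(s,0)u_n\bigr)\bigl(U_{V_n}(t,s)^*w_n\bigr)\,dx\,ds .
\]
By the Aubin--Lions lemma the last two factors lie in compact subsets of $L^2((0,t)\times M)$. Their products lie in a compact subset of $L^1$, so the integral tends to $0$.

(ii) We use the logarithmic convexity argument of \cite{AN}. Let $b=k(\beta+1)$. At positive times, as long as a solution $\Psi$ does not vanish,
\[
\Bigl|\frac d{dt}\log\|\Psi\|+\cN(\Psi)\Bigr|\le b,\qquad
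\frac d{dt}\cN(\Psi)=\frac{-2\|(A-\cN)\Psi\|^2+2\langle(A-\cN)\Psi,\widehat V\Psi\rangle}{\|\Psi\|^2}\le\frac{b^2}2 .
\]
Hence a nonzero solution never vanishes. Starting at $\Phi_\star$ gives the lower bound.

(iii) The same inequalities give
\[
\cN(T\Psi)\le\int_0^1\cN(\Psi(t))\,dt+C\le\log\frac{\|\Psi\|}{\|T\Psi\|}+C .
\]
Write $S=\sum w_i\Psi_i\otimes\Psi_i$ with orthonormal $\Psi_i$. Average the last inequality against the probability measure $w_i\|T\Psi_i\|^2d\nu/\tr S'$ and apply Jensen's inequality.
\end{proof}

\subsection{Perturbation of solutions with high frequency}

A vector of frequency $R$ shrinks at a rate of order $R$. We show that a small change of the potential reduces the loss over a unit time to $e^{-C\sqrt R}$.

Let $O=B_1\times\dots\times B_k$ be a product of nonempty open sets, and let $\Pi_\mu$ be the spectral projection of $-\Delta$ for $[0,\mu]$. Theorem \ref{spectral} says that $\Pi_\mu\le Ce^{C\sqrt\mu}\,\Pi_\mu1_{B_l}\Pi_\mu$. Take the tensor product of these inequalities, and note that the range of $\Pi_\mu^{\otimes k}$ contains that of $1_{A\le\mu}$. For every unit vector $\Psi$, every $t>0$ and every $\mu\ge0$ we obtain
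\begin{equation}\label{obs}
\|e^{-tA}\Psi\|\le C_Oe^{C_O\sqrt\mu}\bigl(\|e^{-tA}\Psi\|_{L^2(O)}+e^{-t\mu}\bigr).
\end{equation}

\begin{proposition}\label{inject}
Let $V\in\cV([0,1])$ with $\|V\|\le\beta$, let $R\ge1$, and let $\Psi\in\cH$ be a unit vector with $\cN(\Psi)\le R$. There is $\widetilde V$ with $\|\widetilde V-V\|\le\eps$ and $\|T_{\widetilde V}(1,0)\Psi\|\ge e^{-C\sqrt R}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the free solution is visible in a fixed region.}
Fix interior balls $B_1,\dots,B_k$ with disjoint closures such that $|\Phi_\star|\ge c$ near the closure of $O=\prod B_l$. Put $t=1/(2\sqrt R)$ and $\Xi=e^{-tA}\Psi$. By Jensen's inequality, $\|\Xi\|\ge e^{-\sqrt R/2}$. Apply \eqref{obs} with $\mu=KR$, where $K$ is a large constant. The last term is absorbed, and we get $\|\Xi\|_{L^2(O)}\ge e^{-C\sqrt R}$.

By interior elliptic regularity, the $C^1$ norm of $\Xi$ near $O$ is at most a power of $C/t$. Hence there is a product of balls of radius $e^{-C\sqrt R}$, centred in $O$, on which $\Xi\Phi_\star$ has constant sign and modulus at least $e^{-C\sqrt R}$. Taking smooth bump functions $0\le g_l\le1$ in these balls, we arrange that they have disjoint supports in the interior of $M$ and
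\[
\|g_l\|_{\fE}+\|g_l\|_{C^2}\le e^{C\sqrt R},\qquad
|I|\ge e^{-C\sqrt R},\quad\text{where }I=\int_{M^k}g_1(x_1)\cdots g_k(x_k)\,\Xi\,\Phi_\star .
\]

\emph{Step 2: a short pulse.}
For $\zeta\in\mathbb C^k$ let $g_\zeta=\sum\zeta_lg_l$. For $\tau\le1/2$, let $Y_\zeta$ be the potential equal to $g_\zeta/\tau$ at times in $[t,t+\tau]$ and to $0$ at other times. Then
\[
f(\zeta):=\langle T_{Y_\zeta}(1,0)\Psi,\Phi_\star\rangle=e^{-\alpha(1-t-\tau)}\langle\Xi,e^{-\tau A+\widehat g_\zeta}\Phi_\star\rangle .
\]
If all $|\zeta_l|\le1$, Duhamel's formula gives
\[
\|e^{-\tau A+\widehat g_\zeta}\Phi_\star-e^{\widehat g_\zeta}\Phi_\star\|\le C\tau\sup_{0\le s\le1}\|Ae^{s\widehat g_\zeta}\Phi_\star\|\le\tau e^{C\sqrt R}.
\]
The $g_l$ have disjoint supports and $\Xi\Phi_\star$ is symmetric. Therefore the derivative $\partial_{\zeta_1}\cdots\partial_{\zeta_k}$ of $\langle\Xi,e^{\widehat g_\zeta}\Phi_\star\rangle$ at $0$ equals $k!\,I$. Choose $\tau=e^{-C'\sqrt R}$ with $C'$ a large constant. Cauchy's estimate then yields $|\partial_{\zeta_1}\cdots\partial_{\zeta_k}f(0)|\ge e^{-C\sqrt R}$.

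\emph{Step 3: return to $V$.}
Choose $\kappa=e^{-C\sqrt R}$ so that $\|\kappa Y_\zeta\|\le\sum|\zeta_l|$. Put
\[
V_{z,\zeta}=(1-z)V+\kappa Y_\zeta,\qquad F(z,\zeta)=\langle T_{V_{z,\zeta}}(1,0)\Psi,\Phi_\star\rangle .
\]
The function $F$ is entire and bounded by $C$ on the polydisc of radius $3$. Since $F(1,\zeta)=f(\kappa\zeta)$, Step 2 shows that its maximum on the polydisc of radius $2$ is at least $e^{-C\sqrt R}$. By Lemma \ref{potential}(i), $|F|\ge e^{-C\sqrt R}$ at some point of the real cube $[0,\eps/(\beta+k)]^{k+1}$. At this point $\|V_{z,\zeta}-V\|\le\eps$.
\end{proof}

\begin{corollary}\label{universal}
Let $V$ and $R$ be as in Proposition \ref{inject}. There is a finitely supported probability law $\nu$ on the operators $T_{\widetilde V}(1,0)$ with $\|\widetilde V-V\|\le\eps$ such that
\[
\int\tr(TST^*)\,d\nu\ge e^{-C\sqrt R}\qquad\text{for all }S\in\cS_R .
\]
\end{corollary}

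\begin{proof}
Write $S=\sum w_i\Psi_i\otimes\Psi_i$ with orthonormal $\Psi_i$. The vectors with $\cN(\Psi_i)\le2R$ carry total weight at least $1/2$. Each of them has at least half of its squared norm in the range of $1_{A\le4R}$, so there are at most $CR^{kd/2}$ of them. Apply Proposition \ref{inject} to the heaviest one. This gives an admissible $T$ with $\tr(TST^*)>b$, where $b=e^{-C\sqrt R}$.

By compactness, finitely many operators $T_1,\dots,T_n$ suffice for all $S\in\cS_R$. The compact convex set $\{(\tr(T_iST_i^*))_{i\le n}:S\in\cS_R\}$ is disjoint from $(-\infty,b]^n$. A separating functional has nonnegative coefficients. After normalization, these are the weights of $\nu$.
\end{proof}

\subsection{Limits of solution operators with finite rank}

Fix $h>0$. Let $\cU_h$ be the norm closure of $\{U_W(h,0):W\in L^\infty([0,h]\times M)\}$. For an interior point $x$, let $p_x\in H$ be the heat kernel at time $h/2$ with pole $x$. For $\mathbf x=(x_1,\dots,x_k)$, let $K_{\mathbf x}=p_{x_1}\wedge\dots\wedge p_{x_k}$.

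\begin{lemma}\label{rank}
\begin{itemize}
\item[(i)] $\cU_h$ contains every finite sum $\sum b_l\,p_{x_l}\otimes p_{x_l}$ with $b_l\ge0$. In particular $K_{\mathbf x}\otimes K_{\mathbf x}=\Lambda^kU$ for some $U\in\cU_h$.
\item[(ii)] If $0\ne\Psi\in\cH$, then $\langle\Psi,K_{\mathbf x}\rangle\ne0$ on an open and dense set of $\mathbf x\in M^k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g$ be a bounded function, and use the potential $g/\tau$ during $[h/2,h/2+\tau]$ and $0$ otherwise. As $\tau\to0$, the operator $e^{\tau\Delta+g}$ converges strongly to $e^g$. Since $e^{h\Delta/2}$ is compact, $\cU_h$ contains
\[
e^{h\Delta/2}e^ge^{h\Delta/2}=\int_Me^{g(x)}\,p_x\otimes p_x\,dx .
\]
Now let $e^g\,dx$ converge weakly to $\sum b_l\delta_{x_l}$.

(ii) We have $\langle\Psi,K_{\mathbf x}\rangle=\sqrt{k!}\,(e^{-hA/2}\Psi)(\mathbf x)$, a continuous function. If it vanishes on an open product set, letting $\mu\to\infty$ in \eqref{obs} gives $\Psi=0$.
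\end{proof}

We now define a noise. Fix a sequence $(W_i)_{i\ge1}$ of smooth functions that is dense in $C([0,h]\times M)$. Let $\pi$ be the law of the pair $\iota=(i,z)$, where $i$ has probability $2^{-i}$ and $z$ is uniform in $[0,\eps/(\beta+\|W_i\|)]$. Put
\[
V^\iota=(1-z)V+zW_i .
\]
If $\|V\|\le\beta$, then $\|V^\iota-V\|\le\eps$. The same holds for the supremum norm.

\begin{lemma}\label{identity}
Let $V\in L^\infty([0,h]\times M)$, and let $G$ be a continuous polynomial map from the bounded operators on $H$ to a Banach space. If $G(U_{V^\iota}(h,0))=0$ for $\pi$-almost every $\iota$, then $G=0$ on $\cU_h$.
\end{lemma}

\begin{proof}
For each $i$ the expression is analytic in $z\in\R$, so it vanishes at $z=1$. The operators $U_{W_i}(h,0)$ are dense in $\cU_h$ by Lemma \ref{basic}(i).
\end{proof}

\begin{lemma}\label{junction}
Let $R\ge1$ and $\eta\in(0,1)$. There are $c_1=c_1(h,R)>0$ and $c_2=c_2(h,R,\eta)>0$ with the following property. Let $\|V\|_\infty\le\beta$ and $S,Q\in\cS_R$, and put
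\[
X_\iota=S^{1/2}T^*QTS^{1/2},\qquad T=T_{V^\iota}(h,0).
\]
Then
\begin{itemize}
\item[(i)] $\int\tr X_\iota\,d\pi\ge c_1$;
\item[(ii)] $\int\|X_\iota-(\tr X_\iota)\rho\|_{\HS}^2\,d\pi\ge c_2$ for every operator $\rho$ with $\|\rho\|_{\HS}\le1-\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
The data range over a compact metrizable set, if $V$ has the weak$^*$ topology, $S$ and $Q$ the trace norm topology, and $\rho$ the weak Hilbert--Schmidt topology. By Lemma \ref{basic}(i) and Fatou's lemma, both integrals are lower semicontinuous. So it suffices to show that they never vanish.

If one of them vanishes, Lemmas \ref{identity} and \ref{rank}(i) show that its integrand also vanishes for $T=K_{\mathbf x}\otimes K_{\mathbf x}$. For this $T$,
\[
X=\langle QK_{\mathbf x},K_{\mathbf x}\rangle\;S^{1/2}K_{\mathbf x}\otimes S^{1/2}K_{\mathbf x}.
\]
By Lemma \ref{rank}(ii), applied to eigenvectors of $S$ and of $Q$, we can choose $\mathbf x$ so that $X\neq0$. Then $\tr X>0$. Moreover $X/\tr X$ is a projection of rank one, so it has Hilbert--Schmidt norm $1$ and differs from $\rho$. Both cases are therefore impossible.
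\end{proof}

\subsection{Opening a gap between singular values}

The next proposition is the main step. It is essential that $R_*$ does not depend on $\eta$ or $N$.

\begin{proposition}\label{gap}
There is $R_*$ such that for every $\eta\in(0,1)$ there is $N_0$ with the following property. Let $N\ge N_0$ be an integer and let $V\in\cV([0,N])$ with $\|V\|\le\beta$. Then there are a potential $\widetilde V$ with $\|\widetilde V-V\|\le\eps$, decomposable unit vectors $\Phi,\Psi$ of frequency at most $R_*$, and a number $s$ such that
\begin{equation}\label{gapeq}
\|T_{\widetilde V}(N,0)-s\,\Psi\otimes\Phi\|<\eta s,\qquad s>2^{-N}\|T_V(N,0)\| .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a noise with bounded mean frequency.}
Let $R$ be a large constant, fixed below. On each interval $[n-1,n]$ consider four laws for the operator $T_{\widetilde V}(n,n-1)$:
\begin{itemize}
\item the point mass at $\widetilde V=V$;
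\item the law given by Corollary \ref{universal};
\item the law given by Corollary \ref{universal} for the time-reversed potential, transported by $T\mapsto T^*$;
\item the law of $\widetilde V=V^\iota$ under $\pi$, with $h=1$.
\end{itemize}
Let $\nu_n$ be their mixture with weights $\frac12,\frac16,\frac16,\frac16$. Let $T_1,\dots,T_N$ be independent with laws $\nu_1,\dots,\nu_N$, and let $\mathbf E$ be the expectation. Define
\[
G_n=T_n\cdots T_1,\qquad S_n=G_nG_n^*,\qquad \overline S_n=\mathbf ES_n,\qquad
Q_n=\mathbf E\bigl[(T_N\cdots T_{n+1})^*(T_N\cdots T_{n+1})\bigr],
\]
with $Q_N=\mathrm{id}$.

By Lemma \ref{basic}(i) and (ii), $\cN(\overline S_1)\le C$. If $\cN(\overline S_n)\le R$, then $\tr\overline S_{n+1}\ge\frac16e^{-C\sqrt R}\tr\overline S_n$ by Corollary \ref{universal}. Hence $\cN(\overline S_{n+1})\le C\sqrt R$ by \eqref{freq}. The same argument applies to $Q_n$, backwards in $n$. We fix $R$ with $C\sqrt R\le R$ and obtain
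\begin{equation}\label{mean}
\cN(\overline S_n)\le R\quad(1\le n\le N),\qquad \cN(Q_n)\le R\quad(0\le n\le N-1).
\end{equation}

\emph{Step 2: a change of measure.}
Let $Z=\mathbf E\|G_N\|_{\HS}^2$, and let $\hP$ be the probability with density $\|G_N\|^2_{\HS}/Z$. Let $\mathcal F_n$ be generated by $T_1,\dots,T_n$. Put
\[
\Gamma_n=G_n^*Q_nG_n=\mathbf E[G_N^*G_N\mid\mathcal F_n],\qquad\rho_n=\Gamma_n/\tr\Gamma_n .
\]
The density of $\hP$ on $\mathcal F_n$ is $\tr\Gamma_n/Z$. So $(\rho_n)$ is a $\hP$-martingale with values in the unit ball of the Hilbert--Schmidt operators. Its increments are orthogonal. Hence there is $n\in[1,N-2]$, fixed from now on, such that
\begin{equation}\label{incr}
\hE\|\rho_{n+1}-\rho_n\|_{\HS}^2\le\frac1{N-2}.
\end{equation}
By \eqref{mean} and Lemma \ref{junction}(i),
\[
Z=\int\tr(Q_{n+1}T\overline S_nT^*)\,d\nu_{n+1}\ge c\,\tr\overline S_n\,\tr Q_{n+1}.
\]
Also $\tr\Gamma_n\le C\tr S_n\tr Q_{n+1}$. Therefore, for every $R'\ge R$,
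\begin{equation}\label{tight}
\hP\bigl(\cN(S_n)>R'\bigr)\le\frac{C\,\mathbf E\bigl[\tr S_n\,;\,\cN(S_n)>R'\bigr]}{\tr\overline S_n}\le\frac{C\,\cN(\overline S_n)}{R'}\le\frac C{R'} .
\end{equation}

\emph{Step 3: $\rho_N$ is almost of rank one.}
Condition on $\mathcal F_n$. The operator $G_n$ is injective with dense range, so $G_n=S_n^{1/2}O$ with $O$ orthogonal. Put $S=S_n/\tr S_n$, $Q=Q_{n+1}/\tr Q_{n+1}$, $\rho=O\rho_nO^*$, and $X=S^{1/2}T^*QTS^{1/2}$ with $T=T_{n+1}$. Then $O\rho_{n+1}O^*=X/\tr X$. Under $\hP$, the conditional law of $T$ has density $\tr X/\int\tr X\,d\nu_{n+1}$ with respect to $\nu_{n+1}$. Since $\tr X\le C$, we get
\[
\hE\bigl[\|\rho_{n+1}-\rho_n\|^2_{\HS}\mid\mathcal F_n\bigr]\ge c\int\|X-(\tr X)\rho\|_{\HS}^2\,d\nu_{n+1}.
\]
Let $\eta'\in(0,1)$. By Lemma \ref{junction}(ii), the right side is at least $c\,c_2(1,R',\eta')$ whenever $\cN(S_n)\le R'$ and $\|\rho_n\|_{\HS}\le1-\eta'$. With \eqref{incr} and \eqref{tight} this gives
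\[
\hP\bigl(\|\rho_n\|_{\HS}\le1-\eta'\bigr)\le\frac C{R'}+\frac C{(N-2)\,c_2(1,R',\eta')} .
\]
By the martingale property, $\hE\|\rho_N\|_{\HS}\ge\hE\|\rho_n\|_{\HS}$. Choosing first $\eta'$, then $R'$, then $N$, we conclude that $\hE\|\rho_N\|_{\HS}\to1$ as $N\to\infty$, uniformly in $V$.

\emph{Step 4: choice of a sample.}
Let $s_1\ge s_2\ge\cdots$ be the singular values of $G_N$. Then $\|\rho_N\|_{\HS}^2\le s_1^2/\sum s_i^2$. Hence, for large $N$, each of the following events has $\hP$-probability at least $7/8$:
\[
\sum s_i^2<(1+\eta^2)s_1^2,\qquad \sum s_i^2\ge\frac Z8,\qquad \cN(G_NG_N^*)\le8R,\qquad\cN(G_N^*G_N)\le8R .
\]
For the first event this is Step 3, and for the second it follows from the definition of $\hP$. For the last two, use Markov's inequality and the identities $\hE\,\cN(G_NG_N^*)=\cN(\overline S_N)$ and $\hE\,\cN(G_N^*G_N)=\cN(Q_0)$.

Take a sample in all four events. Let $\widetilde V$ be its potential, let $s=s_1$, and let $\Phi,\Psi$ be the top right and left singular vectors of $G_N$. They are decomposable, being exterior products of singular vectors of $U_{\widetilde V}(N,0)$. We have $s_2<\eta s_1$ and $s_1^2\ge\frac12\sum s_i^2$. So $\Phi$ and $\Psi$ have frequency at most $R_*:=16R$. Finally, the point masses give $Z\ge2^{-N}\|T_V(N,0)\|^2$. Thus $s\ge\frac142^{-N/2}\|T_V(N,0)\|$, which suffices for $N\ge5$.
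\end{proof}

\subsection{Products of operators close to rank one}

The following cone argument is standard. Compare \cite{Ru79} and the avalanche principle of \cite{GS}.

\begin{lemma}\label{cone}
Let $0<c\le1$ and $\eta\le c^2/8$. For $n\in\mathbb Z$ let $B_n=\Psi_n\otimes\Phi_n+\cR_n$ act on the complexification of $\cH$, where $\Phi_n,\Psi_n$ are real and
\[
\|\Phi_n\|=1,\qquad\|\Psi_n\|\le1,\qquad|\langle\Psi_n,\Phi_{n+1}\rangle|\ge c,\qquad\|\cR_n\|\le\eta .
\]
Then there are numbers $\kappa_n$, and vectors $\xi_n,\ell_n$ of norm at most $C=C(c)$, such that $\langle\xi_n,\ell_n\rangle=1$, $B_n\xi_n=\kappa_n\xi_{n+1}$, $B_n^{\top}\ell_{n+1}=\kappa_n\ell_n$, and for $m>n$
\begin{equation}\label{coneeq}
|\kappa_n-\langle\Psi_n,\Phi_{n+1}\rangle|\le\frac{2\eta}c,\qquad
\Bigl\|\frac{B_{m-1}\cdots B_n}{\kappa_{m-1}\cdots\kappa_n}-\xi_m\otimes\ell_n\Bigr\|\le C2^{n-m}.
\end{equation}
The numbers $\kappa_n$ depend holomorphically on $(\cR_j)$. If the $B_n$ are real multiples of real exterior powers and the $\Phi_n$ are decomposable, then $\xi_n$ and $\ell_n$ are real and decomposable.
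\end{lemma}

\begin{proof}
Let $\mathcal C_n=\{\xi:\langle\xi,\Phi_n\rangle=1,\ \|\xi\|\le2/c\}$. For $\xi\in\mathcal C_n$ put $\kappa_n(\xi)=\langle B_n\xi,\Phi_{n+1}\rangle$. This number is within $2\eta/c\le c/4$ of $\langle\Psi_n,\Phi_{n+1}\rangle$, and $\|B_n\xi\|\le5/4$. So the map $\xi\mapsto B_n\xi/\kappa_n(\xi)$ sends $\mathcal C_n$ into $\mathcal C_{n+1}$, with Lipschitz constant at most $4\eta/c^2\le1/2$.

Let $\xi_n$ be the limit, as $j\to\infty$, of the images of $\Phi_{n-j}$ in $\mathcal C_n$. Let $\kappa_n=\kappa_n(\xi_n)$. The limit is uniform, which gives holomorphy.

The orbit $\xi^{(m)}$ of any $\xi\in\mathcal C_n$ satisfies $\|\xi^{(m)}-\xi_m\|\le C2^{n-m}$. Hence $\prod_{m\ge n}\kappa_m(\xi^{(m)})/\kappa_m$ converges geometrically. Write $\widehat B_{m,n}$ for the normalized product in \eqref{coneeq}. We have shown that $\widehat B_{m,n}\xi$ is within $C2^{n-m}$ of a multiple of $\xi_m$, with a bounded coefficient that does not depend on $m$. Every unit vector is a bounded linear combination of two elements of $\mathcal C_n$. So \eqref{coneeq} holds with $\ell_n=\lim_m\widehat B_{m,n}^\top\Phi_m$. The remaining claims follow from the limit formulas for $\xi_n$ and $\ell_n$.
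\end{proof}

\section{Proof of Theorem A}\label{s4}

\subsection{Construction of the perturbation}

Let $R_*$ be given by Proposition \ref{gap}, and let $h\in\{1,\sqrt2\}$. Apply Lemma \ref{junction}(i) with $S=\Psi\otimes\Psi$ and $Q=\Phi\otimes\Phi$. We obtain $c_0>0$ such that, for $\|V\|\le\beta$ and unit vectors $\Psi,\Phi$ of frequency at most $R_*$, there is $\widetilde V$ with
\begin{equation}\label{connect}
\|\widetilde V-V\|\le\eps,\qquad|\langle T_{\widetilde V}(h,0)\Psi,\Phi\rangle|>c_0 .
\end{equation}
Let $C_0=e^{2k(\beta+1)}$, which bounds $\|T_{\widetilde V}(h,0)\|$. Put $c_*=c_0/C_0$ and $\eta=c_*^2/16$. Fix a large integer $N\ge N_0(\eta)$.

We cut the time axis at points $t_n$ with $t_{n+1}-t_n\in\{N+1,N+\sqrt2\}$. In case (i), take $t_n=n(N+1)$. In case (ii), Theorem \ref{rudolph} represents $\theta$ as a special flow over $(\Sigma,m)$ whose roof takes these two values, and the $t_n$ are the times of the visits to $\Sigma$. Let $\bar\tau\ge N$ be the mean of the roof.

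First apply Proposition \ref{gap} on each interval $[t_n,t_n+N]$, obtaining $s_n,\Phi_n,\Psi_n$. Then apply \eqref{connect} on $[t_n+N,t_{n+1}]$ to the pair $\Psi_n,\Phi_{n+1}$, and call the resulting operator $J_n$. The intervals do not overlap, so this defines $\widetilde V$ with $\|\widetilde V-V\|\le\eps$.

In case (ii) the choices can be made measurably. Indeed, fix the difference $W=\widetilde V-V$ and the data $s,\Phi,\Psi$. By Lemma \ref{basic}(i), the strict inequalities \eqref{gapeq} hold on a weak$^*$ open set of potentials $V$. A bounded set of potentials is second countable in this topology. So a countable list of quadruples $(W,s,\Phi,\Psi)$ serves all $V$, and we always use the first one that works. The same applies to \eqref{connect}, for each of the countably many pairs of vectors that occur. The restriction of $V_\sigma$ to a time interval is a weak$^*$ measurable function of $\sigma\in\Sigma$. Hence $\widetilde V\in\cV(\Omega)$.

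For a complex potential $V'$ write
\[
B_n:=\frac{T_{V'}(t_{n+1},t_n)}{C_0s_n}=\frac{J_n\Psi_n}{C_0}\otimes\Phi_n+\cR_n .
\]
For $V'=\widetilde V$ we have $\|\cR_n\|<\eta$. By \eqref{gapeq} and Lemma \ref{basic}(ii), $s_n$ is bounded below in terms of $N$. So there is a uniform $\delta>0$ such that $\|\cR_n\|\le c_*^2/8$ whenever $\|V'-\widetilde V\|<\delta$. By \eqref{connect}, Lemma \ref{cone} applies on this ball with $c=c_*$.

\subsection{Exponential separation}

Let $V'$ be a real potential in the ball, and drop it from the notation. For $t_n\le t<t_{n+1}$, let $\xi(t)$ be a unit vector proportional to $T(t,t_n)\xi_n$. Let $\ell(t)$ be the multiple of $T(t_{n+1},t)^*\ell_{n+1}$ with $\langle\xi(t),\ell(t)\rangle=1$.

The two vectors $T(t,t_n)\xi_n$ and $T(t_{n+1},t)^*\ell_{n+1}$ are bounded. Their inner product is $C_0s_n\kappa_n$, whose modulus is bounded below. So their norms are bounded below, and $\|\ell(t)\|\le C$. Define $a(t,s)$ by $T(t,s)\xi(s)=a(t,s)\xi(t)$. Then \eqref{coneeq} gives, for $t\ge s$,
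\begin{equation}\label{rankone}
|a(t,s)|\ge C^{-1}e^{-C(t-s)},\qquad
\Bigl\|\frac{T(t,s)}{a(t,s)}-\xi(t)\otimes\ell(s)\Bigr\|\le Ce^{-\gamma(t-s)},
\end{equation}
where $\gamma=(\log2)/(N+2)$.

The vectors $\xi(t)$ and $\ell(t)$ are decomposable. Let $E(t)$ be the $k$-plane of $\xi(t)$, and let $F(t)$ be the orthogonal complement of the $k$-plane of $\ell(t)$. Then $U(t,s)E(s)=E(t)$ and $U(t,s)F(s)\subset F(t)$. The product of the cosines of the principal angles between $E(t)$ and $F(t)^\perp$ equals $1/\|\ell(t)\|$. Hence the projection $P(t)$ onto $E(t)$ along $F(t)$ has norm at most $C$.

Write $U=U(t,s)$. Let $\sigma_1\ge\dots\ge\sigma_k$ be the singular values of $U|_{E(s)}$, with right singular vectors $e_1,\dots,e_k$. Their product is $|a(t,s)|$. So $\sigma_k\ge|a(t,s)|/\|U\|^{k-1}\ge C^{-1}e^{-C(t-s)}$.

Let $v\in F(s)$ be a unit vector and $\Xi=e_1\wedge\dots\wedge e_{k-1}\wedge v$. Then $\langle\Xi,\ell(s)\rangle=0$, and \eqref{rankone} yields
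\[
\sigma_1\cdots\sigma_{k-1}\operatorname{dist}(Uv,E(t))\le\|T(t,s)\Xi\|\le Ce^{-\gamma(t-s)}\sigma_1\cdots\sigma_k .
\]
Since $Uv\in F(t)$, we have $\|Uv\|\le C\operatorname{dist}(Uv,E(t))$. Therefore $\|Uv\|\le Ce^{-\gamma(t-s)}\sigma_k$. This proves $k$-separation in both cases.

\subsection{Analyticity and the lower bound}

In case (ii), \eqref{coneeq} and Birkhoff's theorem give
\begin{equation}\label{formula}
\bar\tau\,L_k(V')=\int_\Sigma\log|C_0s_0\kappa_0(V')|\,dm .
\end{equation}
On the complex ball, $C_0\kappa_0(V')/\langle J_0\Psi_0,\Phi_1\rangle$ is within $1/4$ of $1$. Its principal logarithm is a bounded holomorphic function of $V'$, and so is the integral of this logarithm over $\Sigma$. Thus $L_k$ is real analytic on the real ball.

Finally, $|C_0\kappa_0|\ge3c_0/4$, and $s_0>2^{-N}\|T_V(N,0)\|\ge2^{-N}C_0^{-1}\|T_V(t_1,0)\|$. By subadditivity, $\int\log\|T_V(t_1,0)\|\,dm\ge\bar\tau L_k(V)$. So \eqref{formula} gives
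\[
L_k(\widetilde V)\ge L_k(V)-\log2-\frac CN ,
\]
with $C$ independent of $N$. For large $N$ this is at least $L_k(V)-1$. \qed

\section{Proof of Theorem B}\label{s5}

\subsection{Simplicity and analyticity}

Let $\mathcal O_j$ be the union of all the balls constructed in the proof of Theorem A(ii) for the index $j$. It is open and dense. On $\mathcal O_j$, the $j$-th singular value of $U_V(t,\omega)$ is at least $C^{-1}e^{-Ct}$, and it exceeds the next one by a factor $C^{-1}e^{\gamma t}$. So $\lambda_j$ is finite and $\lambda_j>\lambda_{j+1}$. Since $\lambda_j=L_j-L_{j-1}$, part (i) holds with $\cG_k=\mathcal O_1\cap\dots\cap\mathcal O_k$.

\subsection{Nonresonance}

An integer relation among the $\lambda_j$ is an integer relation among the $L_j$, and $L_1,\dots,L_k$ are continuous on $\cG_k$. So for part (ii) it suffices to prove the following: if $n_1,\dots,n_k$ are integers with $n_k\ne0$, then $\sum n_jL_j$ is not constant on any ball in $\cG_k$.

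Suppose it is constant on the closed ball of radius $\eps$ about $V$. Let $\beta\ge\max(1,\|V\|)$. For each $j\le k$, estimate \eqref{rankone} holds for $\Lambda^jU_{V_\omega}$ with objects $\xi_j,\ell_j,a_j$ and constants independent of $\omega$. The lines spanned by $\xi_j$ and $\ell_j$ are limits of singular directions, so they are measurable functions of the potential along the orbit. For a potential $Y$ on $[0,1]$ put
\[
F_j(\omega,Y)=\frac{\langle\Lambda^jU_Y(1,0)\,\xi_j(0),\ell_j(1)\rangle}{a_j(1,0)} .
\]
Then $F_j(\omega,V_\omega)=1$. Decreasing $\eps$, we may assume that $|F_j-1|\le1/2$ whenever $\|Y-V_\omega\|_\infty\le\eps$. Let $\pi$ be the noise of Section \ref{s3} for $h=1$ and these $\beta,\eps$.

\emph{Step 1: a local identity.}
Let $N$ be large, and take a section $(\Sigma,m)$ with return times $N+1$ and $N+\sqrt2$. Fix $\iota$ and a measurable set $\Sigma'\subset\Sigma$. Define $V'$ by replacing $V_\sigma$ with $V_\sigma^\iota$ on the time interval $[0,1]$, for each $\sigma\in\Sigma'$. If $\tau$ is the return time of $\sigma$ and $Y$ is the potential used on $[0,1]$, then \eqref{rankone} gives
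\[
\Lambda^jU_{V'}(\tau,\sigma)=a_j(\tau,0)\bigl[\xi_j(\tau)\otimes\Phi+O(e^{-\gamma N})\bigr],\qquad
\Phi=\frac{\Lambda^jU_Y(1,0)^*\ell_j(1)}{a_j(1,0)} .
\]
Here $\langle\xi_j(0),\Phi\rangle=F_j(\sigma,Y)$, so $1/2\le\|\Phi\|\le C$. Apply Lemma \ref{cone} after normalizing $\Phi$, and compare with the case $\Sigma'=\emptyset$. As in \eqref{formula} we obtain
\[
\bar\tau\,\bigl(L_j(V')-L_j(V)\bigr)=\int_{\Sigma'}\log F_j(\sigma,V_\sigma^\iota)\,dm+O(e^{-\gamma N}),
\]
uniformly in $\iota$ and $\Sigma'$.

Put $\Theta(\sigma,\iota)=\sum n_j\log F_j(\sigma,V^\iota_\sigma)$. Taking for $\Sigma'$ the sets where $\Theta(\cdot,\iota)$ is positive or negative, we find $\int|\Theta|\,dm=O(e^{-\gamma N})$. Hence there are points $\sigma_N$ with $\int|\Theta(\sigma_N,\iota)|\,d\pi\to0$.

Pass to a subsequence along which $V_{\sigma_N}|_{[0,1]}$ converges weak$^*$ to some $V_\infty$, and the vectors $\xi_j(0)$ and $\ell_j(1)/a_j(1,0)$ converge weakly to some $\xi_j^\infty$ and $\ell_j^\infty$. Let $G_j(U)=\langle\Lambda^jU\xi_j^\infty,\ell_j^\infty\rangle$. The solution operators are compact and converge in norm. So $F_j(\sigma_N,V^\iota_{\sigma_N})$ converges to $G_j(U_{V_\infty^\iota}(1,0))$, which therefore lies in $[1/2,3/2]$. In particular $\xi_j^\infty$ and $\ell_j^\infty$ are nonzero. By Fatou's lemma,
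\begin{equation}\label{relation}
\prod_{n_j>0}G_j(U)^{n_j}=\prod_{n_j<0}G_j(U)^{-n_j}
\end{equation}
for $U=U_{V_\infty^\iota}(1,0)$ and almost every $\iota$. By Lemma \ref{identity}, \eqref{relation} holds on $\cU_1$.

\emph{Step 2: the identity fails.}
Take $U=\sum_{l<k}b_l\,p_{x_l}\otimes p_{x_l}\in\cU_1$. Its rank is less than $k$, so $G_k(U)=0$. For $j<k$, $G_j(U)$ is a polynomial in the $b_l$. The coefficient of $b_1\cdots b_j$ is
\[
\langle\xi_j^\infty,p_{x_1}\wedge\dots\wedge p_{x_j}\rangle\,\langle\ell_j^\infty,p_{x_1}\wedge\dots\wedge p_{x_j}\rangle .
\]
By Lemma \ref{rank}(ii) we can choose the points so that these coefficients are nonzero for all $j<k$. We can then choose $b_l>0$ so that $G_j(U)\ne0$ for all $j<k$. Exactly one side of \eqref{relation} vanishes, a contradiction. \qed

\section{Proof of Theorem C}\label{s6}

\subsection{Incompleteness lowers the growth of volumes}

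For $\mu\ge\mu_1$ let $\Pi$ be the spectral projection of $-\Delta$ for $[0,\mu]$, and let $k=k(\mu)$ be its rank. For a real or complex potential $V$ on $\Omega\times M$ define
\[
u_\mu(V)=L_k(V)+\sum_{j\le k}\mu_j-\operatorname{Re}\int_\Omega\tr\bigl(\Pi V(\omega,\cdot)\bigr)\,d\mP,
\qquad D(\mu)=\sum_{j\le k}\frac1{1+\mu-\mu_j}.
\]

\begin{lemma}\label{deficit}
If $\|V\|_\infty\le\beta$, then $u_\mu(V)\le C_\beta D(\mu)$, with $C_\beta$ independent of $\mu$. If moreover $V$ is real and not complete, there is $c>0$ such that $u_\mu(V)\le C_\beta D(\mu)-c\mu$ for all large $\mu$.
\end{lemma}

\begin{proof}
Let $Q$ be an orthogonal projection of rank $k$ whose range lies in the form domain of $\Delta$. Put $h_j=\|(1-Q)\varphi_j\|^2$ and $X=\tr(-\Delta Q)-\sum_{j\le k}\mu_j$. Since $\tr Q=k$,
\[
X=\sum_{j\le k}(\mu-\mu_j)h_j+\sum_{j>k}(\mu_j-\mu)\|Q\varphi_j\|^2\ge\sum_{j\le k}(\mu-\mu_j)h_j .
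\]
We have $Q-\Pi=Q(1-\Pi)-(1-Q)\Pi$. The two terms have the same nonzero singular values, namely the sines of the principal angles between the two ranges. So the trace norm of $Q-\Pi$ is at most $2\sum_{j\le k}\sqrt{h_j}$. For $0\le h\le1$ and $g\ge0$ we have $2\beta\sqrt h\le gh/2+C_\beta/(1+g)$. Therefore
\[
|\tr((Q-\Pi)V)|\le X/2+C_\beta D(\mu).
\]

Let $\Psi(t)$ be the exterior product of $k$ independent solutions, and let $Q(t)$ be the orthogonal projection onto their span. Then
\begin{equation}\label{volume}
\frac d{dt}\log\|\Psi\|=\tr(\Delta Q)+\operatorname{Re}\tr(QV)\le-\sum_{j\le k}\mu_j+\operatorname{Re}\tr(\Pi V)-\frac{X(t)}2+C_\beta D(\mu).
\end{equation}
The norm of an exterior power is attained at a decomposable vector. Since $X\ge0$, the first claim follows from Birkhoff's theorem.

Now let $V$ be real, and suppose $E_\infty(\omega)\ne H$ on a set of positive measure. If $w\perp E_\infty(\theta_1\omega)$ and $w\neq0$, then $U_V(1,\omega)^*w$ is nonzero, orthogonal to $E_\infty(\omega)$, and in the form domain of $\Delta$. So there are $R>0$, a set $\Omega'$ of positive measure, and unit vectors $w(\omega)\perp E_\infty(\omega)$ with $\|\nabla w(\omega)\|^2\le R$ for $\omega\in\Omega'$.

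We may assume $L_k(V)>-\infty$. By Theorem \ref{MET} we can choose the $k$ solutions in $E_\infty$, with volume growth rate $L_k$. When $\theta_t\omega\in\Omega'$, the operator $Q(t)+w\otimes w$ is an orthogonal projection, where $w=w(\theta_t\omega)$. Among orthogonal projections of finite rank, $\Pi$ minimizes the trace against $-\Delta-\mu$. Hence $X(t)\ge\mu-R$ at these times. Averaging \eqref{volume} in time gives
\[
u_\mu(V)\le C_\beta D(\mu)-\tfrac12\mP(\Omega')(\mu-R).
\]

It remains to treat superexponential decay. The reversed flow $\theta_{-t}$ with the same $V$ generates the adjoint cocycle, which has the same $L_k$ and the same $u_\mu$. Let $v$ be a solution in one of its Oseledets spaces, and let $u$ solve \eqref{eq}. Then $\langle u(t),v(-t)\rangle$ is constant. If $u$ decays superexponentially, this constant is $0$. So if the Oseledets spaces of the reversed flow span $H$ almost surely, then $u=0$. Consequently, if $V$ is not complete, the previous argument applies to $\theta$ or to its reversal.
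\end{proof}

\subsection{Conclusion of the proof}

We have $\int_\Lambda^{2\Lambda}D(\mu)\,d\mu\le C\Lambda^{d/2}\log\Lambda$ for large $\Lambda$. So we can fix $\mu^{(n)}\in[2^n,2^{n+1}]$, for all large $n$, with
\[
D(\mu^{(n)})/\mu^{(n)}\le Cn\,2^{n(d/2-2)} .
\]
This tends to $0$ because $d\le3$; the dimension is used nowhere else. Write $u_n=u_{\mu^{(n)}}$. By Lemma \ref{deficit},
\begin{equation}\label{criterion}
\limsup_{n\to\infty}\frac{u_n(V)}{\mu^{(n)}}\ge0\quad\Longrightarrow\quad V\text{ is complete}.
\end{equation}

(i) The function $z\mapsto L_k(zV)$ on $\mathbb C$ is the decreasing limit of the subharmonic functions $2^{-m}\int\log\|\Lambda^kU_{zV}(2^m,\omega)\|\,d\mP$. So $z\mapsto u_n(zV)$ is subharmonic. It vanishes at $z=0$. By Lemma \ref{deficit}, it is at most $CD(\mu^{(n)})$ on the disc $|z|<4\varrho$, with $C$ depending on $\varrho$ and $V$. Lemma \ref{potential}(ii) gives
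\[
\int_{-\varrho}^{\varrho}\frac{|u_n(zV)|}{\mu^{(n)}}\,dz\le C\,\frac{D(\mu^{(n)})}{\mu^{(n)}}\longrightarrow0 .
\]
By Fatou's lemma, $\liminf_n|u_n(zV)|/\mu^{(n)}=0$ for almost every real $z$. Now apply \eqref{criterion}.

(ii) For $m\in\N$, let $\mathcal W_m$ be the union over $n\ge m$ of the interiors of the sets $\{V:u_n(V)>-\mu^{(n)}/m\}$. By \eqref{criterion}, every potential in $\bigcap_m\mathcal W_m$ is complete. We show that the open set $\mathcal W_m$ is dense.

By the proof of (i), the potentials $V$ with $\liminf_n|u_n(V)|/\mu^{(n)}=0$ are dense. For such $V$, choose $n\ge m$ with $u_n(V)>2-\mu^{(n)}/m$. Apply Theorem A(ii) with $k=k(\mu^{(n)})$ and any $\eps<1/k$. Then
\[
u_n(\widetilde V)\ge u_n(V)-1-k\eps>-\mu^{(n)}/m ,
\]
and $u_n$ is continuous near $\widetilde V$. So $\widetilde V\in\mathcal W_m$. \qed

\section{Appendix}

\subsection{The spectral inequality}

\begin{theorem}[\cite{JL}; see also {\cite[Theorem 1]{BM}}]\label{spectral}
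For every nonempty open set $B\subset M$ there is $C$ such that
$\|u\|_{L^2(M)}\le Ce^{C\sqrt\mu}\|u\|_{L^2(B)}$
for all $\mu\ge0$ and all $u\in\operatorname{span}\{\varphi_j:\mu_j\le\mu\}$.
\end{theorem}

\subsection{Two facts from potential theory}

\begin{lemma}\label{potential}
\begin{itemize}
\item[(i)] For $n\in\N$ and $\eta\in(0,1)$ there is $\vartheta>0$ with the following property. If $F$ is holomorphic and $|F|\le1$ on the polydisc of radius $3$ in $\mathbb C^n$, then $|F|\le(\max_{[0,\eta]^n}|F|)^\vartheta$ on the closed polydisc of radius $2$.
\item[(ii)] If $u$ is subharmonic on $\{|z|<4\varrho\}$, $u\le K$ and $u(0)=0$, then $\int_{-\varrho}^\varrho|u(x)|\,dx\le C\varrho K$, with an absolute constant $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The harmonic measure of $[0,\eta]$ in the disc of radius $3$ is bounded below on the disc of radius $2$. Apply the two-constants theorem in each variable in turn.

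(ii) The function $K-u$ is nonnegative and superharmonic, with value $K$ at $0$. It is the sum of a nonnegative harmonic function and a Green potential. For the first, use Harnack's inequality. For the second, use $\int_{-\varrho}^\varrho G(x,\zeta)\,dx\le C\varrho\,G(0,\zeta)$, where $G$ is the Green function of the disc. This last estimate is clear for $|\zeta|\le2\varrho$, and follows from Harnack's inequality otherwise.
\end{proof}

\subsection{Sections of aperiodic flows}

\begin{theorem}[Rudolph \cite{Rud}]\label{rudolph}
Let $p,q>0$ with $p/q$ irrational. Every aperiodic ergodic measurable flow on a Lebesgue probability space is isomorphic to a special flow over an ergodic automorphism of a probability space $(\Sigma,m)$, with a roof function taking only the values $p$ and $q$.
\end{theorem}

\end{document}
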